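\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newenvironment{result}[1]{\par\medskip\noindent$\bullet$~\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand\pf{\noindent\emph{Proof.}\ }
\newcommand\eop{\hfill$\Box$\par\medskip}
\newcommand\gb{\bar{\mathfrak g}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cU{\mathcal U}
\newcommand\eps{\varepsilon}
\newcommand\ii{{\rm i}}
\newcommand\ee{{\rm e}}
\newcommand\Gid{G_{\rm id}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\wt{wt}

\begin{document}

\begin{center}
{\Large\bf RATIONALITY AND FIXED POINT RESOLUTION}\\[.6em]
{\Large\bf FOR ALL WZW COSET THEORIES}\\[1.2em]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}{\bf Abstract.}\\
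We prove that the chiral algebra of every coset of a unitary WZW theory by a closed connected subgroup is $C_2$-cofinite and rational, and that its conformal net is completely rational. Field identification and fixed point resolution thereby become theorems for all these cosets, including the maverick ones, and the resolved S-matrix obeys the Verlinde formula. For diagonal cosets the eigenspaces of Fuchs, Schellekens and Schweigert are shown to be irreducible and to exhaust the spectrum. The main step is that a unitary subalgebra of finite Jones index in a WZW chiral algebra is $C_2$-cofinite.
\end{quote}

\section{Introduction}

The coset construction \cite{gko} supplies many of the models of two-dimensional conformal field theory. For most cosets, however, it has not been shown that the result is a rational theory. The rules by which the spectrum is extracted from branching functions have therefore rested on assumptions. Fuchs, Schellekens and Schweigert \cite{fss,fss4} resolved the field identification fixed points of generalized diagonal cosets by splitting each branching space into eigenspaces of diagram automorphisms. They assumed that these eigenspaces are irreducible and checked the integrality of the fusion rules in examples. They also posed the question whether every embedding gives a consistent theory.

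In this paper we answer that question affirmatively for compact groups at positive integral levels, by proving that the coset chiral algebra is strongly rational. The results are stated in Section 2 and proved in Sections 3--5. In Section 6 we combine them with known categorical results to resolve the fixed points of an arbitrary coset. Section 7 treats identifications by simple currents and diagonal cosets.

\section{Coset conformal field theories}

Let $\gb$ be a semisimple Lie algebra, with a positive integral level for each simple ideal. The chiral algebra $V$ of the WZW theory is a unitary vertex operator algebra with $V_1=\gb$. We write $\Omega$ for its vacuum, $c$ for its central charge and $\cH$ for its Hilbert space completion. The mode $v_m$ of a homogeneous vector $v$ lowers the weight by $m$, and $v_{(n)}=v_{n+1-\wt v}$.

A vertex operator algebra $B$ is \emph{$C_2$-cofinite} if the span $C_2(B)$ of all $u_{(-2)}v$ has finite codimension. It is \emph{strongly rational} if it is in addition rational, simple, self-dual and of CFT type. Its modules then form a modular tensor category, whose S-matrix describes the modular transformation of the trace functions and gives the fusion rules by the Verlinde formula \cite{huang}.

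We also use the conformal net $I\mapsto\cA(I)$ of $V$ \cite{cklw}. The closure of a current smeared in an interval $I\subset S^1$ is affiliated with the factor $\cA(I)$. A unitary subalgebra $B\subset V$ generates a subnet $\cB$, and commutants of subalgebras correspond to commutants of subnets \cite[Section 7]{cklw}. Let $e$ be the projection of $\cH$ onto the closure of $B$. By Takesaki's theorem there are conditional expectations $E:\cA(I)\to\cB(I)$, compatible with inclusions of intervals, such that
\begin{equation}\label{E} E(y)\,e=e\,y\,e\,. \end{equation}
By the \emph{index} of $B$ we mean the Jones index of $E$ \cite{index}.

A \emph{denominator} is a strongly rational unitary subalgebra $U\subset V$ whose non-vacuum irreducible modules have positive weights and whose net $\cU$ is completely rational \cite{klm}. The coset chiral algebra $W$ is the commutant of $U$ in $V$. It is the kernel of the Virasoro generator $L_0^U$ of $U$, and $U\otimes W$ is a unitary subalgebra containing the conformal vector of $V$.

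Every closed connected subgroup of the compact simply connected group of $\gb$ gives a denominator. If $\gb'$ is its Lie algebra, take for $U$ the affine algebra of $[\gb',\gb']$ times the double commutant of the Heisenberg algebra of the centre of $\gb'$. The second factor is a lattice algebra. Its lattice has full rank, because the centre is spanned by elements of the coroot lattice of $\gb$, and the corresponding extremal weight vectors of $V$ lie in the double commutant. Affine and lattice nets are completely rational \cite{tener,lattice}.\footnote{According to \cite{oai} the conditions on the weights and on the net hold for every strongly rational unitary vertex operator algebra. We do not need this.} For this $U$, the algebra $W$ is the commutant of the $\gb'$-currents.

Strong rationality of $W$ is known for special families, such as parafermions \cite{para}, simply laced diagonal cosets with one level equal to one \cite{acl}, and some further diagonal cosets \cite{lin1}. Even $(B_3)_3/(G_2)_3$, of central charge $15/8$, is listed as undecided in \cite{land}. McRae \cite{mcrae} reduced the general problem to $C_2$-cofiniteness. Riesen \cite{riesen} recently proved $C_2$-cofiniteness for orbifolds by finite groups, but $U\otimes W$ is in general not an orbifold of $V$. For nets, Xu \cite{xu} proved that $U\otimes W$ has finite index for several series of type $A$, and his conjectures predict this for all cosets.

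Our main result is the following.
\begin{result}{Theorem 1}
For every denominator $U\subset V$ the coset algebra $W$ is strongly rational.
\end{result}
\noindent It follows from two independent statements.
\begin{result}{Theorem 2}
The index of $U\otimes W$ in $V$ is at most $\mu=\sum_X d_X^2$, where $X$ runs over the irreducible sectors of $\cU$ and $d_X$ is the dimension of $X$. The coset net is completely rational.
\end{result}
\begin{result}{Theorem 3}
A unitary subalgebra $B\subset V$ which contains the conformal vector and has finite index is $C_2$-cofinite.
\end{result}

Indeed, these two theorems show that $U\otimes W$ is $C_2$-cofinite, and hence so is $W$. The commutant of $W$ is a simple conformal extension of $U$, so it is strongly rational \cite{ext}. Main Theorem 5 of \cite{mcrae} applies to two mutual commutants in a strongly rational algebra, with quasi-primary conformal vectors. It states that if one is strongly rational and the other is $C_2$-cofinite, then the second is strongly rational as well. This gives Theorem 1.\footnote{Factors ${\rm u}(1)_{2m}$ in the numerator are covered too. Replace each by ${\rm su}(2)_m$ and include its parafermion algebra in the denominator.}

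\section{Finiteness of the index}

To prove Theorem 2 we express $E$ as an average over the Verlinde loops of $\cU$. Averages of this kind are familiar for subnets already known to have finite index \cite{bisch}; the derivation below does not assume this. Put $B=U\otimes W$.

The sectors of $\cU$ form a modular category, and the representation $\pi$ of $\cU$ on $\cH$ is a direct sum of irreducible sectors \cite{klm}. The sum of the vacuum subrepresentations is $e\cH$. In one direction, each vector $w\Omega$ with $w$ in the coset net generates a vacuum representation, and these representations span $e\cH$. In the other, the stress tensor of $U$ is locally affiliated with $\cU$. The vacuum vector of any vacuum subrepresentation is therefore annihilated by $L_0^U$, and lies in the closure of $W$.

Fix an interval $I$, and a larger interval $\tilde I$ which contains intervals $I_L$ and $I_R$ on the two sides of $I$. For each irreducible sector $X$ choose endomorphisms $\rho_L$ and $\rho_R$ of types $X$ and $\bar X$, localized in $I_L$ and $I_R$, and an isometry $v_X\in\Hom({\rm id},\rho_L\rho_R)$. For the vacuum sector take $v_0=1$. By Haag duality $v_X$ belongs both to $\cU(\tilde I)$ and to $\cU(I')$, where $I'$ is the complement of $I$. It thus has two images on $\cH$,
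\[ v_X^+=\pi_{\tilde I}(v_X)\in\cA(\tilde I)\,,\qquad v_X^-=\pi_{I'}(v_X)\in\cA(I')\,, \]
and they agree on $\Omega$.

The product $v_X^{+*}v_X^-$ is the monodromy operator of \cite{frs}. To evaluate it in an irreducible sector $\alpha$, represent $\alpha$ by an endomorphism $\sigma$ localized in $I$. The product becomes $\sigma(v_X)^*v_X$. By naturality, $\sigma(v_X)$ is $v_X$ followed by the braiding of $\rho_L\rho_R$ with $\sigma$. Since $\rho_L$ and $\rho_R$ lie on opposite sides of $\sigma$, this braiding is trivial for one of them and equals the full monodromy for the other. The product is therefore the normalized Hopf link $S_{X\alpha}/(d_XS_{0\alpha})$, up to a complex conjugation which depends on conventions and does not affect the next step. Unitarity of $S$ gives
\[ \sum_X\frac{d_X^2}{\mu}\,v_X^{+*}v_X^-=e\,. \]

For $y\in\cA(I)$ locality implies $v_X^{+*}y\,v_X^+\Omega=v_X^{+*}y\,v_X^-\Omega=v_X^{+*}v_X^-\,y\Omega$. Hence the two sides of
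\begin{equation}\label{loop} E(y)=\sum_X\frac{d_X^2}{\mu}\,v_X^{+*}\,y\,v_X^+ \end{equation}
agree on $\Omega$. They are equal, because $\Omega$ is separating for $\cA(\tilde I)$. Keeping only the term $X=0$ we find $E(y)\ge y/\mu$ for $y\ge0$. This Pimsner--Popa inequality says that the index is at most $\mu$. Complete rationality passes from $\cA$ to subnets of finite index and to their tensor factors \cite{longo}. This proves Theorem 2.

\section{Currents in states of high energy}

We prove Theorem 3 by contradiction. If $B$ is not $C_2$-cofinite, there are states of arbitrarily high weight $N$ which at the length scale $N^{-1/2}$ look like ground states for $B$, although their energy density at that scale is of order one. Finite index forces them to be ground states for the currents as well, and this is incompatible with the Sugawara formula. The present section contains the estimates that we need.

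For a smooth function $f=\sum f_mz^m$ of $z=\ee^{\ii\theta}$ and for $x\in\gb$, put $x(f)=\sum f_mx_m$ and $T(f)=\sum f_mL_m$. These operators preserve the smooth vectors of $L_0$. With $\kappa$ the level form and a prime denoting $d/d\theta$, they obey
\[ [x(f),y(g)]=[x,y](fg)+\kappa(x,y)\sum_m m f_mg_{-m}\,,\qquad [T(g),x(f)]=x(\ii gf')\,. \]
On vectors $\xi$ of weight at most $M$ one has the standard bounds
\begin{equation}\label{lin}
\|x_m\xi\|\le C(1+|m|+M)^{1/2}\|\xi\|\,,\qquad \|L_m\xi\|\le C(1+|m|)^{3/2}(1+M)\|\xi\|\,.
\end{equation}

Choose a hermitian basis $t^a$ of $\gb$ such that $L_n=\frac12\sum_{a,m}{:}t^a_mt^a_{n-m}{:}$. Then $\sum_a\kappa(t^a,t^a)=c$. For real $h$ we have, as quadratic forms on smooth vectors,
\begin{equation}\label{sos}
K(h):=T(h^2)+\frac c{8\pi}\int h'^2\,d\theta\ \ge\ \sum_a\Big(\tfrac12\,t^a(h)^2+\sum_{m\ge1}t^a(hz^m)^*\,t^a(hz^m)\Big)\ \ge\ 0\,.
\end{equation}
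For a trigonometric polynomial $h$ the first inequality is an equality on $V$: the normal ordered part of the sum is $T(h^2)$, and its vacuum expectation value is $\frac c4\sum_jj^2|h_j|^2$. The general case follows by continuity of the partial sums. This is an elementary form of the energy inequality of \cite{fh}.

\medskip
Suppose now that $B$ is not $C_2$-cofinite. Then for infinitely many $N$ there is a unit vector $\phi=\phi_N\in B$ of weight $N$ orthogonal to $C_2(B)$. If $u\in B$ is quasi-primary and $m>\wt u$, the adjoint of $u_m$ has the form $\tilde u_{(n)}$ with $\tilde u\in B$ and $n\le-2$. It maps $B$ into $C_2(B)$, so $u_m\phi=0$. Since $B$ is spanned by derivatives of quasi-primary vectors, the same holds for all homogeneous $u\in B$. For $v\perp B$, skew symmetry shows that $v_m\phi\perp B$. Altogether
\begin{equation}\label{sing}
e\,v_m\phi=0\quad\mbox{for homogeneous }v\in V,\ m>\wt v\,;\qquad L_m\phi=0\quad\mbox{for }m\ge3\,.
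\end{equation}

We put $\eps=N^{-1/2}$ and $\omega=\langle\phi,\cdot\,\phi\rangle$. From now on $N$ is large, and constants do not depend on it. The numbers $w_m=\sum_a\|t^a_m\phi\|^2$ satisfy
\begin{equation}\label{sug} \tfrac12w_0+\sum_{m\ge1}w_m=N\,. \end{equation}
The first estimate says that this sum is concentrated on $m$ of order at most $\sqrt N$.

\begin{result}{Lemma 1}
For every $\beta>0$ one has $\sum_{m\ge1}\ee^{\beta\eps m}w_m\le C_\beta N$.
\end{result}
\pf Let $\eta_a=\sum_{m\ge1}\ee^{\sigma m}t^a_m\phi$ and $Z(\sigma)=\sum_a\|\eta_a\|^2=\sum_{m\ge1}\ee^{2\sigma m}w_m$. For $n\ge3$, (\ref{sing}) gives $L_nt^a_m\phi=-m\,t^a_{m+n}\phi$, so that
\[ \sum_a\langle\eta_a,L_n\eta_a\rangle=-\ee^{-\sigma n}\sum_{m>n}(m-n)\,\ee^{2\sigma m}w_m\le0\,. \]
Take an integer $M\ge4$ and $h=(2M+1)^{-1/2}\sum_{|n|\le M}z^n$. Then
\[ T(h^2)=\sum_{|n|\le2M}\Big(1-\frac{|n|}{2M+1}\Big)L_n\,, \]
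and the constant in (\ref{sos}) is at most $cM^2/4$. We use $\sum_a\langle\eta_a,K(h)\eta_a\rangle\ge0$ for $0\le\sigma\le1/M$. The terms with $|n|\le2$ contribute at most $CNZ$, by (\ref{lin}). Of the other terms we keep those with $3\le|n|\le M$. This yields
\[ \frac{M-2}{\ee}\,\Big(\tfrac12Z'-MZ\Big)\le C(N+M^2)\,Z\,. \]
Thus $Z'/Z\le C(M+N/M)$, and $Z(1/M)\le N\exp\big(C(1+N/M^2)\big)$ by (\ref{sug}). Now choose $M=\lfloor2/(\beta\eps)\rfloor$.\eop

Next we bound products of currents by the local energy, in the spirit of \cite{ctw}. Introduce the rotation invariant norms $\|f\|_k=\sum_{j=0}^k\eps^{j-1}\int|f^{(j)}|\,d\theta$. They control the Fourier coefficients through
\begin{equation}\label{four} |f_m|\le C_k\,\eps\,\|f\|_k\,(1+\eps|m|)^{-k}\,. \end{equation}

\begin{result}{Lemma 2}
For $x^1,\dots,x^n\in\gb$ there are $C$ and $k$ such that, for all smooth $f_i$,
\[ \|x^1(f_1)\cdots x^n(f_n)\phi\|\le C\prod_i\|f_i\|_k\,. \]
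\end{result}
\pf Consider the $N$-dependent operators $G+\sum_mG_mL_m$ in which the scalar $G$ is bounded and $|G_m|\le C_k\eps^2(1+\eps|m|)^{-k}$ for all $k$. This class is closed under commutators. Indeed, the structure constant and the summation each cost a factor $\eps^{-1}$, and the central term is of order $\eps^4\eps^{-4}$. The class is also closed under restricting the sum to $m\le-3$, to $|m|\le2$ or to $m\ge3$. A product of such operators can therefore be written as a sum of products in which the three types occur in this order. By (\ref{sing}) only products of the middle type have a non-zero expectation value in $\phi$, and these values are bounded by (\ref{lin}). So $\omega$ is bounded on every product from the class, in terms of finitely many of the defining constants.

By a partition of unity at scale $\eps$ we may assume that each $f_i$ is supported in an arc of length $\eps$. Choose a real $h$ which equals $1$ near these $n$ arcs, with each $\|h\|_k$ bounded independently of their positions. Then $\hat K=1+\eps K(h)\ge1$ belongs to the above class, so $\|\hat K^j\phi\|\le C_j$ for all $j$.

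If $f$ is supported in these arcs, then $t^a(f)=\sum_mf_m\,t^a(hz^m)$. For a smooth vector $\eta$ and $m>0$ the commutation relations give
\[ \|t^a(hz^{-m})\eta\|^2\le\|t^a(hz^m)\eta\|^2+C\eps m\|\eta\|^2\,. \]
With (\ref{sos}), (\ref{four}) and the Cauchy--Schwarz inequality we obtain
\[ \|t^a(f)\eta\|\le C\|f\|_2\,\langle\eta,\hat K\eta\rangle^{1/2}\le C\|f\|_2\,\|\hat K\eta\|\,. \]
Moreover $[\hat K,t^a(f)]=t^a(\ii\eps f')$ and $\|\eps f'\|_k\le\|f\|_{k+1}$. We remove the currents one at a time from the left, commuting the resulting powers of $\hat K$ to the right. This reduces the claim to the bounds on $\|\hat K^j\phi\|$.\eop

For $F\in C_c^\infty(\mathbb R)$ we write $x[F]=x(f)$ with $f(\theta)=F(\theta/\eps)$. Then $\|f\|_k=\sum_{j\le k}\int|F^{(j)}|$ is independent of $N$. The third estimate extends (\ref{sing}) from local fields to products of smeared currents.

\begin{result}{Lemma 3}
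Fix $\delta>0$ and $F_1,\dots,F_n\in C_c^\infty(\mathbb R)$. The part of $e\,x^1[F_1]\cdots x^n[F_n]\phi$ of weight at most $N-\delta\sqrt N$ tends to zero in norm as $N\to\infty$.
\end{result}
\pf Write $x(z)=\sum_lx_lz^{-l}$ and $\Delta=\prod_{i<j}(z_i-z_j)^2$. For $\delta\sqrt N\le m\le N$ let $P(z_1,\dots,z_n)$ be the component of weight $N-m$ of $\Delta\,x^1(z_1)\cdots x^n(z_n)\phi$. By locality it does not depend on the order of the currents.

The coefficient of $\prod z_i^{-l_i}$ in $P$ is a fixed linear combination of vectors $x^1_{l_1+d_1}\cdots x^n_{l_n+d_n}\phi$ with $d_i\ge0$ and $\sum d_i=n(n-1)$. Here $\sum l_i=m-n(n-1)>0$. Hence $l=\max l_i$ is positive and all $|l_i|\le nl$. Let the current with the largest $l_i$ act first. We see that the coefficient vanishes for $l>N$. By Lemma 1 and (\ref{lin}) its norm is at most $C_\beta N^{n/2}\ee^{-\beta\eps l}$, for every $\beta$.

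Choose $R$ such that all $F_i$ are supported in $[-R,R]$. On the polydisc $|z_i-1|\le3R\eps$ the corresponding monomial is bounded by $\exp(6Rn^2\eps l)$. So $P$ is a Laurent polynomial with $\|P\|\le CN^{2n}$ on this polydisc.

By associativity, the Taylor series of $P/(z_1\cdots z_n)$ at $(1,\dots,1)$ is $v(z)_m\phi$, where
\[ v(z)=\Delta\;Y(x^1,z_1-1)\cdots Y(x^n,z_n-1)\,\Omega\,. \]
The term of degree $d$ in $v(z)$ has weight $d+n-n(n-1)\le d+1$. Thus by (\ref{sing}) the function $eP$ vanishes at $(1,\dots,1)$ to order at least $m-1$. The Schwarz lemma gives $\|eP\|\le CN^{2n}(2/3)^m$ for $|z_i-1|\le2R\eps$. By Cauchy's estimates each derivative of $eP$ obeys the same bound for $|z_i-1|\le R\eps$, with a larger power of $N$.

Finally, the component of weight $N-m$ of the smeared product is obtained by pairing $eP\prod F_i(\theta_i/\eps)$ with the boundary value of $1/\Delta$ from the region $|z_1|>\dots>|z_n|$. That boundary value is a distribution of finite order on the torus, independent of $N$. The component therefore has norm at most $N^C(2/3)^m$, and we can sum over $m\ge\delta\sqrt N$.\eop

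\section{Cofiniteness}

So far the index $\lambda<\infty$ of $B$ has not been used. It enters through the following inequality, which takes the place that Noether's degree bound has for orbifolds in \cite{riesen}.

Let $I_1,\dots,I_r$ be disjoint intervals, lying in this order in an interval $I$. For each $l$ take $n$ operators $y_s\in\cA(I_l)$, and let $\bar Q_l$ be the average of the corresponding $y_s^*y_s$. For a choice $\mathbf s=(s_1,\dots,s_r)$ of one operator from each interval, and for $0\le j\le r$, put
\[ X_j=y_{s_1}\cdots y_{s_j}\,,\qquad Y_j=y_{s_{j+1}}\cdots y_{s_r}\,. \]

\begin{result}{Lemma 4}
With this notation,
\begin{equation}\label{rec}
\frac{(r+1)^2}{\lambda}\,\omega(\bar Q_1\cdots\bar Q_r)\le\frac{r+1}{r}\sum_{l=1}^r\omega(\bar Q_l^{\,r})
+2\max_{\mathbf s}\sum_{i<j}\|Y_j^*Y_i\phi\|\,\|eX_i^*X_j\phi\|\,.
\end{equation}
\end{result}
\pf The algebra generated by $\cA(I)$ and $e$ has a conditional expectation $E_1$ onto $\cA(I)$ with $E_1(e)=1/\lambda$ \cite{index}. The element $\Xi=\sum_{j=0}^rX_jeY_j$ satisfies $E_1(\Xi)=(r+1)X_r/\lambda$. By (\ref{E}) the Schwarz inequality $E_1(\Xi)^*E_1(\Xi)\le E_1(\Xi^*\Xi)$ reads
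\[ \frac{(r+1)^2}\lambda\,X_r^*X_r\le\sum_{i,j=0}^rY_i^*\,E(X_i^*X_j)\,Y_j\,. \]
We apply $\omega$ and average over $\mathbf s$. For $i\le j$ the operator $E(X_i^*X_j)$ is localized in the smallest subinterval of $I$ containing $I_1,\dots,I_j$, so it commutes with $Y_j$. As $e\phi=\phi$, a term with $i<j$ equals $\langle Y_j^*Y_i\phi,eX_i^*X_j\phi\rangle$. The terms with $i>j$ are the complex conjugates.

The $j$th diagonal term averages to $\omega\big(E(\bar Q_1\cdots\bar Q_j)\,\bar Q_{j+1}\cdots\bar Q_r\big)$. The $\bar Q_l$ commute, so for numbers $q_l\ge0$ the inequality of arithmetic and geometric means gives
\[ E(\bar Q_1\cdots\bar Q_j)\,q_{j+1}\cdots q_r\le\frac1r\Big(\sum_{l\le j}E(\bar Q_l^{\,r})+\sum_{l>j}q_l^r\Big)\,. \]
The $\bar Q_l$ with $l>j$ commute with all operators in this inequality, and by the spectral theorem they may be substituted for the $q_l$. Since $\omega\circ E=\omega$, each of the $r+1$ diagonal terms is at most $\frac1r\sum_l\omega(\bar Q_l^{\,r})$.\eop

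We can now show that the currents cannot lower the energy of $\phi$ at the scale $\sqrt N$.

\begin{result}{Lemma 5}
Let $x\in\gb$, $p>0$ and $g\in C_c^\infty(-1,1)$. For $\ell\ge1$ put $F_\ell(t)=g(t/\ell)\,\ee^{\ii pt}$. Then $\limsup_{N\to\infty}\|x[F_\ell]\phi\|=O(\ell^{-k})$ for every $k$.
\end{result}
\pf Fix an integer $r\ge\lambda$. For $s=1,\dots,nr$ let $y_s$ be the closure of $x[F_\ell(\,\cdot-3s\ell)]$, and group these operators into $r$ consecutive blocks of length $n$. They are affiliated with the algebras of disjoint intervals, so the positive operators $Q_s=y_s^*y_s$ commute strongly. The vector $\phi$ lies in the domain of every monomial in them. Apply Lemma 4 to $y_s1_{[0,b]}(Q_s)$ and let $b\to\infty$. By polar decomposition and dominated convergence, (\ref{rec}) holds for the $y_s$ themselves.

Consider first the last term of (\ref{rec}). The norms in Lemma 2 are $O(\ell)$ for each of our test functions, so $\|Y_j^*Y_i\phi\|\le C\ell^{2r}$. The operator $D=\eps(L_0-N)$ satisfies $D\phi=0$ and $[D,x[F]]=x[\ii F']$. The product $X_i^*X_j$ contains $j$ currents of frequency $p$ and $i$ currents of frequency $-p$. Each application of $D+(j-i)p$ to $X_i^*X_j\phi$ therefore differentiates one envelope $g$ and gains a factor $1/\ell$. By Lemma 2,
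\[ \big\|\big(D+(j-i)p\big)^kX_i^*X_j\phi\big\|\le C_k\,\ell^{2r-k}\,. \]
For $i<j$ this bounds the part of $X_i^*X_j\phi$ on which $D\ge-p/2$. By Lemma 3, $e$ annihilates the remaining part in the limit $N\to\infty$. The upper limit of the last term of (\ref{rec}) is thus at most $C_k\ell^{4r-k}$. The constant does not depend on $n$, because the norms in Lemma 2 are rotation invariant.

Next regard the $Q_s$ as random variables in the state $\omega$. Their joint distribution is invariant under shifts of $s$, since $\phi$ is an eigenvector of the rotations. By Lemma 2 all their moments are bounded in $N$. Pass to a subsequence along which $\omega(Q_1)=\|x[F_\ell]\phi\|^2$ tends to its upper limit. Along a further subsequence all joint distributions and moments converge to those of a stationary sequence $Q_1,Q_2,\dots$.

For this sequence the ergodic theorem says that, as $n\to\infty$, each block average $\bar Q_l$ converges in $L^r$ to one and the same random variable $\Theta\ge0$, with $\mathbb E\,\Theta=\mathbb E\,Q_1$. So (\ref{rec}) becomes
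\[ (r+1)\Big(\frac{r+1}\lambda-1\Big)\,\mathbb E\,\Theta^r\le C_k\,\ell^{4r-k}\,. \]
The coefficient on the left is positive, $\mathbb E\,Q_1\le(\mathbb E\,\Theta^r)^{1/r}$, and $k$ is arbitrary.\eop

It remains to exclude a constant background value of the currents. Here semisimplicity of $\gb$ is needed. The argument adapts the one by which Tanimoto \cite{tani} proved uniqueness of ground states for loop algebras.

Take $g\ge0$ with $\int g^2=2\pi$, and put $F=\ell^{-1/2}F_\ell$. Then $|F|^2$ does not depend on $p$. Call a vector \emph{negligible} if the upper limit of its norm for $N\to\infty$ tends to zero as $\ell\to\infty$.

\begin{result}{Lemma 6}
For every $x\in\gb$ the vector $x[\,|F|^2]\phi$ is negligible.
\end{result}
\pf Let $x^+$, $x^-$, $x^0=[x^+,x^-]$ be an ${\rm sl}(2)$-triple with $x^-$ adjoint to $x^+$. Such elements $x^0$ span $\gb$. Put $y_\pm=x^\pm[F]$ and $X=x^0[\,|F|^2]$. Then $[y_\pm,y_\pm^*]=\pm X+\kappa_0p$, with $\kappa_0=\kappa(x^+,x^-)$. Since $y_\pm y_\pm^*\ge0$,
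\begin{equation}\label{tan} \mp X\le y_\pm^*y_\pm+\kappa_0p\,. \end{equation}
The vectors $y_\pm\phi$ are negligible by Lemma 5. So are
\[ y_\pm X\phi=Xy_\pm\phi\mp2\,x^\pm[\,|F|^2F]\phi\,. \]
For the second term this is Lemma 5 with envelope $g^3$. For the first it follows from $\|Xy_\pm\phi\|^2\le\|y_\pm\phi\|\,\|X^2y_\pm\phi\|$ and Lemmas 2 and 5.

Evaluate the upper bound on $X$ from (\ref{tan}) in $\phi+X\phi$, evaluate the upper bound on $-X$ in $\phi-X\phi$, and add. Up to terms which vanish in the double limit,
\[ 4\|X\phi\|^2\le2\kappa_0p\,\big(1+\|X\phi\|^2\big)\,. \]
As $X$ is independent of $p$, we may let $p$ tend to zero.\eop

To finish the proof, consider the measures $\nu_N=N^{-1}\sum_{m\ge0}w_m\,\delta_{\eps m}$ on $[0,\infty)$. By (\ref{sug}) their mass lies between $1$ and $2$, and by Lemma 1 they are tight. A subsequence converges weakly to a measure $\nu$ of mass at least $1$.

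For $G\in C_c^\infty(\mathbb R)$ put $\hat G(q)=\frac1{2\pi}\int G(t)\,\ee^{-\ii qt}dt$. The Fourier coefficients of $G(\theta/\eps)$ are $\eps\,\hat G(\eps m)$, and vectors of different weights are orthogonal. Hence
\[ \int|\hat G|^2\,d\nu\le\limsup_{N\to\infty}\sum_a\|t^a[G]\phi\|^2\,. \]
For $G=|F|^2$ we have $\hat G(0)=1$, so Lemma 6 gives $\nu(\{0\})=0$. For $G=F_\ell$ we have $|\hat G(q)|\ge\ell\,\hat g(0)\cos1$ when $|q-p|\le1/\ell$, so Lemma 5 gives $\nu([p-1/\ell,p+1/\ell])=O(\ell^{-2})$. The distribution function of $\nu$ therefore has derivative zero at every $p>0$, and $\nu((0,\infty))=0$. Thus $\nu=0$, a contradiction. This proves Theorem 3, and with it Theorem 1.

\section{Fixed point resolution in coset theories}

For irreducible modules $\cH_\Lambda$ of $V$ and $\cH_{\Lambda'}$ of $U$, write $a=(\Lambda;\Lambda')$. The branching space $\cH_a=\Hom_U(\cH_{\Lambda'},\cH_\Lambda)$ is a $W$-module. Let $\cD=\Rep V\boxtimes(\Rep U)^{\rm rev}$, and identify $a$ with its simple object $\Lambda\boxtimes\Lambda'^*$. The S-matrix of $\cD$ is $S^{\cD}=S\otimes S'^*$, where $S$ and $S'$ belong to $V$ and $U$.

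The categorical description of a coset that is \emph{assumed} to be rational is due to Fr\"ohlich, Fuchs, Runkel and Schweigert \cite{ffrs}; see also \cite{xu,drx}. Theorem 1 removes the assumption.

\begin{result}{Corollary 1}
Let $n_a$ be the number of states of coset weight zero in $\cH_a$. Then $A=\bigoplus_an_a\,a$ is a connected commutative separable algebra in $\cD$. There is a ribbon equivalence $\Phi$ from $\Rep W$ to the category of local $A$-modules, which takes $\cH_a$ to the local part of $A\otimes a$. In particular, every irreducible $W$-module occurs in a branching space.
\end{result}
\pf By Theorem 1 and \cite{ext}, $V$ is a commutative separable algebra in the modular category $\Rep W\boxtimes\Rep U$, and its local modules form $\Rep V$. The fusion category of all its modules has Drinfeld centre $\Rep W\boxtimes\cD^{\rm rev}$ \cite[Corollary 3.30]{dmno}. By Frobenius reciprocity, the canonical Lagrangian algebra in this centre is $\bigoplus_a\cH_a\boxtimes a^*$.

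A Lagrangian algebra in a product of two modular categories is given by its intersections with the two factors and a braid-reversing equivalence between their categories of local modules \cite[Section 3]{dno}. Here the intersection with $\Rep W$ is $\cH_{(0;0)}=W$, the tensor unit. Hence the algebra equals $\bigoplus_MM\boxtimes\Phi(M)^*$, summed over the irreducible $W$-modules, with $\Phi$ a braided equivalence onto the local modules of $A=\Phi(W)$. Comparing the two expressions gives
\[ \dim\Hom_W(M,\cH_a)=\dim\Hom_{\cD}(a,\Phi(M))=\dim\Hom_A(A\otimes a,\Phi(M))\,. \]
The twist is preserved, because the weights of $\cH_a$ are congruent to $\Delta_\Lambda-\Delta_{\Lambda'}$ modulo integers. By unitarity, a state of weight zero generates a copy of $W$, so $W$ has multiplicity $n_a$ in $\cH_a$.\eop

The algebra $A$ replaces the identification group. For maverick cosets it contains fields which are not simple currents. Resolving $\cH_a$ amounts to finding the idempotents of $\End_A(A\otimes a)\cong\Hom(a,A\otimes a)$ with local image.

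For $p\in\Hom(a,A\otimes a)$ and $q\in\Hom(b,A\otimes b)$, let $p*q\in\End(a\otimes b)$ be the component of $p\otimes_Aq\in\Hom(a\otimes b,A\otimes a\otimes b)$ along the unit of $A$. Let $\mathcal M_{ab}$ be the monodromy in $\cD$, oriented so that $S^{\cD}_{ab}=S^{\cD}_{00}\tr\mathcal M_{ab}$.

\begin{result}{Corollary 2}
If $p$ and $q$ are idempotents with images $\Phi(M)$ and $\Phi(M')$, then the modular S-matrix of the coset is
\begin{equation}\label{S} S^W_{MM'}=\dim A\cdot S^{\cD}_{00}\,\tr\big(\mathcal M_{ab}\circ(p*q)\big)\,. \end{equation}
Its Verlinde coefficients are the fusion rules of $W$, and so are non-negative integers.
\end{result}
\pf On local summands of $A\otimes a$ and $A\otimes b$, the braiding of local modules is the restriction of the braiding induced from $\cD$. This is because induced and local modules centralize each other in the centre of the category of $A$-modules \cite{dmno}. The trace of an endomorphism of a free $A$-module is the trace in $\cD$ of its component along the unit. The Hopf link of $\Phi(M)$ and $\Phi(M')$ is thus the trace in (\ref{S}). Passing to local modules divides the global dimension by $(\dim A)^2$, which gives the prefactor. The identification with the modular transformation, and the Verlinde formula, follow from Theorem 1 and \cite{huang}.\eop

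When $A$ is decomposed into simple objects $J$, the trace in (\ref{S}) becomes a sum of Hopf links whose two components are joined by a $J$-line. These are the categorical S-matrix elements of one-point blocks on the torus with insertion $J$. Their r\^ole was anticipated in \cite{fss,fss6,bantay}, and diagrams of this type were used for anyon condensation in \cite{erb}.

\section{Simple current identifications and diagonal cosets}

Suppose that $A=\bigoplus_{J\in\Gid}J$ for a group $\Gid$ of simple currents. Then $A\otimes a$ is local if $a$ has zero monodromy charges, and otherwise it has no local part. Its endomorphisms form a twisted group algebra of the stabilizer $G_a$, with basis $u_J\in\Hom(a,J\otimes a)$. The centre is spanned by the $u_J$ with $J$ in a subgroup $G_a^\circ$, the untwisted stabilizer. On this subgroup we normalize the basis so that $u_Ju_K=u_{JK}$.

For a character $\Psi$ of $G_a^\circ$, the idempotent $|G_a^\circ|^{-1}\sum_J\Psi(J)u_J$ projects onto $(|G_a|/|G_a^\circ|)^{1/2}$ copies of one irreducible module $(a,\Psi)$. Since $u_J*u_K=0$ unless $JK=1$, formula (\ref{S}) becomes
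\begin{equation}\label{fssS}
S^W_{(a,\Psi),(b,\tilde\Psi)}=\frac{|\Gid|}{\sqrt{|G_a|\,|G_a^\circ|\,|G_b|\,|G_b^\circ|}}\sum_{J\in G_a^\circ\cap G_b^\circ}\Psi(J)\,S^{[J]}_{ab}\,\tilde\Psi(J)^*\,,
\end{equation}
with $S^{[J]}_{ab}=S^{\cD}_{00}\tr\big(\mathcal M_{ab}\circ(u_J*u_{J^{-1}})\big)$. This is the formula of \cite{fss,fss6}, with $S^{[J]}$ given by one-point blocks. It holds for every coset with identifications of this type, diagonal or not.

Finally, let a simple Lie algebra $\gb'$ be embedded diagonally in a sum $\gb$ of at least two copies of itself, at arbitrary levels. Let $\Gid$ be the centre of its simply connected group, acting on all weights by the same diagram automorphism. We use two results of \cite{fss,fss4}. First, these automorphisms induce isomorphisms $\tau_J:\cH_a\to\cH_{Ja}$, which for $J\in G_a$ form a representation of $G_a$; we write $\cH_a^\Psi$ for its eigenspaces. Second, for fixed $J$ the twining branching functions $b_a^{[J]}=\tr_{\cH_a}\tau_J\,q^{L_0-c_W/24}$, with $a$ running over the fixed points of $J$, transform linearly among themselves under the modular group. Here $c_W$ is the central charge of $W$.

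\begin{result}{Corollary 3}
For a diagonal coset, every $\cH_a^\Psi$ with $a$ of zero monodromy charge and $\Psi$ a character of $G_a$ is a non-zero irreducible $W$-module. With one $a$ from each $\Gid$-orbit, these are all the irreducible $W$-modules, each occurring once. The S-matrix is {\rm(\ref{fssS})} with $G_a^\circ=G_a$.
\end{result}
\pf Each diagram automorphism in $\Gid$ is the product of an element of the diagonal group and a spectral flow along a diagonal coweight $h$. The first fixes $W$ pointwise. The second replaces a state $v$ by $\Delta(h,z)v$, where $\Delta(h,z)$ is an exponential in the modes $h_m$ with $m\ge0$ \cite{li}, and these modes annihilate $W$. So $\tau_J$ intertwines all of $W$, and not only its Virasoro algebra. In particular $n_J=1$ for $J\in\Gid$.

For two factors, Kac and Wakimoto showed that coset weight zero occurs only on the $\Gid$-orbit of $(0;0)$ \cite{kw}; see \cite[Proposition 3.4]{lin2}. For more factors the same follows by induction, since the coset $L_0$ is a sum of commuting non-negative operators belonging to two-factor cosets. Thus $A=\bigoplus_{J\in\Gid}J$. By Corollary 1, $\dim\End_W(\cH_a)=|G_a|$ when $a$ has zero charge, and distinct orbits have no common constituent.

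Now put $q=\ee^{-2\pi t}$ and let $t\to0$. The S-transformation gives
\[ b_a^{[1]}\sim|\Gid|\,S^{\cD}_{a0}\,\ee^{\pi c_W/12t}\,,\qquad b_a^{[J]}=o\big(\ee^{\pi c_W/12t}\big)\quad\mbox{for }J\ne1\,, \]
because the vacuum orbit contains no fixed point of $J\ne1$. Hence the character $|G_a|^{-1}\sum_J\Psi(J)^*\,b_a^{[J]}$ of each eigenspace is non-zero. So $\cH_a$ is a direct sum of $|G_a|$ non-zero submodules, while its endomorphism algebra has dimension $|G_a|$. The summands must then be irreducible and pairwise inequivalent. The endomorphism algebra is commutative, which means $G_a^\circ=G_a$.\eop

This classification was previously obtained for nets of type $A$ \cite{xu}, and for vertex operator algebras assuming rationality and the absence of fixed points \cite{lin2}.

Three questions are not settled here. We have not proved that the one-point matrices $S^{[J]}$ in (\ref{fssS}) agree entry by entry with the S-matrices of the orbit Lie algebras used in \cite{fss}. We have not classified the cosets for which $A$ contains fields other than simple currents. And since the proof of Theorem 3 uses unitarity and the Sugawara formula, it does not cover cosets in arbitrary strongly rational vertex operator algebras.

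\end{document}
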